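\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Divisor sums over ternary forms and Manin's conjecture]{Divisor sums over ternary forms and Manin's conjecture for a family of Fano threefolds}
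\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Riemann Hypothesis for quartic number fields, we prove the Manin--Peyre conjecture for the smooth Fano threefolds $uv=F(x)t^2$, where $F$ is any nonsingular integral ternary quartic form. We also obtain asymptotic formulae for the divisor function over the values of $F$ and, under the same hypothesis for cubic fields, for the ternary divisor function over nonsingular ternary cubic forms. Poisson summation turns these questions into a moment problem for Artin $L$-functions indexed by the lines in the plane, which we treat by Soundararajan's method.
\end{abstract}

\maketitle

\section{Introduction}
Counting rational points of bounded height is one of the basic problems of Diophantine geometry. For a smooth Fano variety over $\Q$ of Picard rank $r$ with a rational point, \textit{Manin's conjecture} \cite{FMT89} predicts that, once accumulating subsets are removed, the number of points of anticanonical height at most $B$ is asymptotic to $cB(\log B)^{r-1}$. A formula for $c$ was proposed by Peyre \cite{Pey95}.

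For smooth Fano threefolds, progress has come mainly from large groups of symmetries. The conjecture holds for flag varieties \cite{FMT89}, toric varieties \cite{BT98} and equivariant compactifications of vector groups \cite{CLT02}. Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG20,BBDG22} proved it for many spherical threefolds. Each of these varieties contains a dense orbit. For Fano threefolds with a conic bundle structure there are upper bounds due to Tanimoto \cite{Tan18}.

Let $F\in\Z[x_1,x_2,x_3]$ be a nonsingular quartic form. We study the threefold
$$X\colon\quad uv=F(x)t^2,$$
where $x\ne0$, $(u,v,t)\neq0$, and $(x;u,v,t)$ is identified with $(\lambda x;\lambda^2\mu u,\lambda^2\mu v,\mu t)$ for nonzero $\lambda,\mu$. This is a smooth Fano threefold of Picard rank $3$. It is a conic bundle over $\PP^2$ which degenerates along a curve of genus $3$, and it has no dense orbit. Over $\mathbb{C}$ these threefolds make up the family 3-9 of Mori and Mukai \cite{MM81} (see \cite{CDFKM23}).

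The number of points on the fibre above $x$ is governed by the divisors of $F(x)$, so we are led to the classical problem of averaging the divisor function $\tau$ over the values of a form. Greaves \cite{Gre70} solved it for irreducible binary cubic forms and Daniel \cite{Dan99} for irreducible binary quartic forms. Leung and Pandey \cite{LP26} recently saved a power for $x_1^4+x_2^4$, in an argument involving a family of cubic Dedekind zeta functions. The higher divisor functions $\tau_k$ have been averaged over some special polynomials by Friedlander and Iwaniec \cite{FI06} and by Blomer \cite{Blo18}.

A third variable makes the quartic problem harder. If the variables have size $P$, one has to count the solutions of $q\mid F(x)$ for $q$ up to $P^2$. For a binary form the primitive solutions lie on $q^{o(1)}$ lattices, and the geometry of numbers reaches this range. For a ternary form they lie on about $q$ lattices of determinant $q^2$, most of which have no nonzero point of size $P$ once $q$ is much larger than $P^{3/2}$. Poisson summation for an individual modulus stops at $P^{3/2}$ as well. The same gap between $P^{3/2}$ and $P^2$ appears for $\tau_3$ and a ternary cubic form. We close it under the \textit{Riemann Hypothesis} (RH) for Dedekind zeta functions. As far as we know, none of the asymptotic formulae below was previously available, even conditionally.

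Let $\|\cdot\|$ be the maximum norm. A rational point of $X$ is represented by primitive integer vectors $x$ and $(u,v,t)$, and an anticanonical height is given by
$$\|x\|\max\big(|u|,|v|,|t|\,\|x\|^2\big).$$
Let $N(B)$ count the points of $X(\Q)$ with $tF(x)\neq0$ and height at most $B$. For any nonsingular ternary form $F$, let $\rho(q)$ be the proportion of points of $\PP^2(\Z/q\Z)$ at which $F$ vanishes. The local densities of $X$ are
$$\omega_p=\Big(1+\frac1p+\frac1{p^2}\Big)\Big(1+\frac1p+\Big(1-\frac1p\Big)\sum_{j\ge1}\rho(p^j)\Big)$$
and, with $x=(x_1,x_2,1)$,
$$\omega_\infty=\int_{\R^3}\frac{du\,dx_1\,dx_2}{|u|\,\|x\|\max(|u|,|F(x)/u|,\|x\|^2)}.$$

\begin{thm}\label{manin}
Let $F\in\Z[x_1,x_2,x_3]$ be a nonsingular quartic form, and assume RH for the Dedekind zeta functions of quartic fields. Then, as $B\to\infty$,
$$N(B)=cB(\log B)^2+O\big(B\log B(\log\log B)^{O(1)}\big),\qquad c=\frac{\omega_\infty}{15}\prod_p\Big(1-\frac1p\Big)^3\omega_p.$$
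The constant $c$ is the one predicted by Peyre.
\end{thm}

In the next theorem, and from now on, a star restricts a sum to the primitive $x\in\Z^3$ with $F(x)\ne0$. We put
$$\mathfrak{S}_2=\prod_p\Big(1-\frac1p\Big)\sum_{j\ge0}\rho(p^j),\qquad \mathfrak{S}_3=\prod_p\Big(1-\frac1p\Big)^2\sum_{j\ge0}(j+1)\rho(p^j).$$

\begin{thm}\label{divisor}
Let $F\in\Z[x_1,x_2,x_3]$ be a nonsingular form of degree $\delta$, and assume RH for the Dedekind zeta functions of number fields of degree $\delta$. If $\delta=4$, then
\begin{equation}\label{tau2}
\sums_{\|x\|\le P}\tau(|F(x)|)=\frac{32\,\mathfrak{S}_2}{\zeta(3)}P^3\log P+O\big(P^3(\log\log P)^{15/4}\big).
\end{equation}
If $\delta=3$, for instance if $F=x_1^3+x_2^3+x_3^3$, then
\begin{equation}\label{tau3}
\sums_{\|x\|\le P}\tau_3(|F(x)|)=\frac{36\,\mathfrak{S}_3}{\zeta(3)}P^3(\log P)^2+O\big(P^3\log P\log\log P\big).
\end{equation}
\end{thm}

\section{Notation}
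We fix a nonsingular integral ternary form $F$ of degree $\delta\in\{3,4\}$ and let $\cC\subset\PP^2$ be the curve $F=0$. When $x$ is understood we write $n=|F(x)|$. The parameter $P$ is large and $\cL=\log P$. Implied constants may depend on $F$ and on a parameter $A\geq1$. In an exponent, $O(1)$ and $O(A)$ have implied constants depending on $F$ alone. A smooth function is \textit{$A$-admissible} if, for every $j\ge0$, its partial derivatives of order $j$ are $O_j(\cL^{Aj})$. We write $e(z)=e^{2\pi iz}$, and $(x,q)$ for the greatest common divisor of $q$ and the coordinates of $x$. The divisor function is extended to negative integers by $\tau(-n)=\tau(n)$. Hooley's functions are
$$\Delta(n)=\max_{Z>0}\#\{d\mid n: Z<d\le eZ\},\qquad \Delta_3(n)=\max_{Z_1,Z_2>0}\#\{(d_1,d_2): d_1d_2\mid n,\ Z_i<d_i\le eZ_i\}.$$
The symbol $\approx$ occurs only in heuristics.

\section{Lines and $L$-functions}
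A primitive vector $c\in\Z^3$ defines a line $c\cdot x=0$. Restricting $F$ to the lattice of integer points on it gives a nonzero binary form $F_c$ of degree $\delta$, well defined up to $\mathrm{GL}_2(\Z)$. Its discriminant is a nonzero form in $c$, the equation of the dual curve. We fix a nonzero integer multiple $F^\vee$ of this form whose coefficients are integers divisible by every prime of bad reduction of $\cC$. We divide the primitive vectors into two sets,
$$\cG=\{c: F_c\text{ is irreducible over }\Q\},\qquad \cE=\{c: F_c\text{ is reducible over }\Q\}.$$

Let $c\in\cG$, so that $F^\vee(c)\ne0$. A root of $F_c$ generates a field $K_c$ of degree $\delta$, which contains an order of discriminant $\disc F_c$ (see \cite{BM72}). Put
$$L(s,c)=\frac{\zeta_{K_c}(s)}{\zeta(s)}=\sum_{q\geq1}\frac{\lambda_c(q)}{q^s}=\prod_pL_p(s,c).$$
This is the Artin $L$-function of a representation of dimension $\delta-1$ with no trivial constituent. The transitive subgroups of $S_3$ and $S_4$ are monomial groups, so $L(s,c)$ is a product of Hecke $L$-functions of nontrivial characters. In particular it is entire. Its conductor is $|\disc K_c|\ll\|c\|^{\delta(\delta-1)}$. Its zeros in the critical strip are zeros of $\zeta_{K_c}$, so it satisfies RH under our hypothesis.

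These $L$-functions enter through the exponential sums
$$S_c(q)=\sum_{\substack{x\bmod q,\ (x,q)=1\\ q\mid F(x)}}e\Big(\frac{c\cdot x}{q}\Big),\qquad b_c(q)=\frac{S_c(q)}{q}\qquad(c\in\Z^3).$$
Since $F$ is homogeneous, $S_c(q)$ does not change when $c$ is multiplied by a unit modulo $q$. The Chinese Remainder Theorem then shows that it is multiplicative in $q$. Let $\nu_c(p)$ be the number of points of $\cC(\FF_p)$ with $c\cdot x=0$. Summing over the multiples of each point gives
$$b_c(p)=\nu_c(p)-\frac{\#\cC(\FF_p)}{p}.$$
Hence
\begin{equation}\label{btrivial}
b_c(p)\ll1\quad\text{if }p\nmid c,\qquad b_c(p)\ll p\quad\text{if }p\mid c.
\end{equation}
If $c\in\cG$ and $p\nmid F^\vee(c)$, then $K_c$ has exactly $\nu_c(p)$ prime ideals of norm $p$. By the Weil bound,
\begin{equation}\label{blambda}
b_c(p)=\lambda_c(p)+O(p^{-1/2})\qquad(c\in\cG,\ p\nmid F^\vee(c)).
\end{equation}

\section{From Divisors to $L$-functions: Heuristics}
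Let $w$ be a smooth weight of compact support on $\R^3$. Poisson summation gives
$$\sum_{\substack{(x,q)=1\\ q\mid F(x)}}w\Big(\frac xP\Big)=\frac{P^3}{q^3}\sum_{c\in\Z^3}S_c(q)\,\widehat w\Big(\frac{Pc}q\Big).$$
We sum this over $q$ of size $D$. The frequency $c=0$ gives the main term, and the other relevant frequencies have size up to $C=D/P$. In view of \eqref{blambda} and Mellin inversion, those in $\cG$ should contribute at most about
\begin{equation}\label{heur}
\frac{P^3}{D^2}\sum_{\|c\|\le C}\Big|\sum_{q\approx D}\lambda_c(q)\Big|\ \lessapprox\ D^{3/2}\cdot\frac1{C^3}\sum_{\|c\|\le C}\int_{-1}^{1}|L(\tfrac12+it,c)|\,dt.
\end{equation}
Ignoring cancellation in the sum over $q$ gives $D^2$, which is smaller than the main term $P^3$ only for $D<P^{3/2}$.

For fixed $t\ne0$ one expects $\log|L(\frac12+it,c)|$ to behave like a Gaussian variable with bounded mean and variance $\frac12\log\log C$. The average in \eqref{heur} should then be about $(\log C)^{1/4}$. Any bound by a power of $\log C$ allows $D$ to come within a power of $\log P$ of $P^2$. This leaves $O(\log\log P)$ dyadic ranges of divisors. As in the work of Daniel \cite{Dan99}, an upper bound from Hooley's $\Delta$-function is enough for them.

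The lines in $\cE$ need a different argument, since $L$-functions of reducible sections have poles. We show that there are about $C^2$ such lines, up to logarithms. They then contribute about $PD$, which again reaches $P^3$ exactly at $D=P^2$.

\begin{remark}
The idea of gaining cancellation over the modulus from the $L$-functions of hyperplane sections goes back to the conditional work of Hooley \cite{Hoo86} and Heath-Brown \cite{HB98} on sums of cubes. Wang \cite{Wan21} refined it by using conjectural mean values of these $L$-functions. In our problem the pointwise bound given by RH would leave about $\log P/\log\log P$ dyadic ranges untreated. The moment bound is what produces the error terms in our theorems.
\end{remark}

\begin{remark}
We do not treat the twisted forms of $X$, such as $y^2+z^2=F(x)t^2$. The corresponding divisor sum has a main term of size $P^3$, so the omitted ranges are no longer negligible.
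\end{remark}

\section{Proofs of the Theorems}
Throughout this section we assume RH for the Dedekind zeta functions of fields of degree $\delta$. Both theorems rest on the following level of distribution.

\begin{lem}\label{level}
For every $A\geq1$ there is an $A'>0$ with the following property. Let $m\in\{1,2\}$, let $k\le\cL^A$ be a positive integer, and let $D_1,\dots,D_m\ge1$ satisfy
$$D:=D_1\cdots D_m\le P^2\cL^{-A'}.$$
Let $\Psi(\xi,z)$ be an $A$-admissible function, supported in $[-2,2]^3\times[\frac12,2]^m$, which vanishes when $F(\xi)=0$. For $d\in\N^m$ write $q=kd_1\cdots d_m$ and $z_d=(d_1/D_1,\dots,d_m/D_m)$. Then
\begin{equation}\label{leveleq}
\sum_{d\in\N^m}\ \sums_{x:\ q\mid F(x)}\Psi\Big(\frac xP,z_d\Big)=\frac{P^3}{\zeta(3)}\sum_{d\in\N^m}\rho(q)\int_{\R^3}\Psi(\xi,z_d)\,d\xi+O\big(P^3\cL^{-A}\big).
\end{equation}
\end{lem}

The proof is completed in Section \ref{exceptionalsec}. Its first step is to bound $\log|L(\frac12+it,c)|$ by a short sum over primes. This is Soundararajan's inequality \cite{Sou09}, in the general form due to Chandee \cite{Cha09}.

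\begin{lem}\label{sound}
There is a constant $A_0\geq 1$, depending only on $F$, such that for $c\in\cG$, $\|c\|\le C$, $|t|\le C$ and $10\le y\le C$ we have
$$\log|L(\tfrac12+it,c)|\le\sum_{p\le y}\frac{b_c(p)w_p}{\sqrt p}+A_0\bigg(\frac{\log C}{\log y}+\log\log C+\sum_{p\mid F^\vee(c)}\frac1{\sqrt p}\bigg).$$
The numbers $w_p\in[-1,1]$ depend on $y$ and $t$ but not on $c$.
\end{lem}

\begin{proof}
Write $-L'/L(s,c)=\sum_r\Lambda_c(r)r^{-s}$, so that $|\Lambda_c(r)|\le3\Lambda(r)$. The analytic conductor of $L(s+it,c)$ is at most $C^{O(1)}$. Theorem 2.1 of \cite{Cha09}, with $\lambda=1$, therefore gives
$$\log|L(\tfrac12+it,c)|\le\Re\sum_{2\le r\le y}\frac{\Lambda_c(r)}{r^{1/2+1/\log y+it}\log r}\,\frac{\log(y/r)}{\log y}+O\Big(\frac{\log C}{\log y}\Big).$$
Proper prime powers contribute $O(\log\log C)$. At the primes we replace $\lambda_c(p)$ by $b_c(p)$. By \eqref{btrivial} and \eqref{blambda} this changes a term by $O(1/p)$ if $p\nmid F^\vee(c)$, and by $O(p^{-1/2})$ otherwise.
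\end{proof}

\subsection{Averaging over Lines}
The coefficient $b_c(p)$ depends only on $c$ modulo $p$. Distinct primes therefore behave independently as long as their product is small compared with the range of $c$.

\begin{lem}\label{random}
There is a constant $A_1$, depending only on $F$, such that if $y\geq10$, $j\in\N$, $y^{3j}\le C$ and $w_p\in[-1,1]$, then
$$\sum_{\substack{c\in\cG\\ \|c\|\le C}}\bigg(\sum_{p\le y}\frac{b_c(p)w_p}{\sqrt p}\bigg)^{2j}\le C^3(A_1j\log\log C)^j.$$
\end{lem}

\begin{proof}
Put $a_c(p)=b_c(p)$ if $p\nmid c$ and $a_c(p)=0$ if $p\mid c$. Then $|a_c(p)|\le M$ for a constant $M$. We replace $b_c$ by $a_c$ and extend the sum to all $c\in\Z^3$ with $\|c\|\le C$.

Expand the power. Each product $a_c(p_1)\cdots a_c(p_{2j})$ has a period at most $y^{2j}$, so its sum over $c$ is $(2C)^3$ times its mean, with an error $O(M^{2j}y^{2j}C^2)$. These errors add up to
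$$\ll M^{2j}y^{2j}C^2\Big(\sum_{p\le y}p^{-1/2}\Big)^{2j}\le(2M)^{2j}C^3.$$
The main term is $(2C)^3\,\mathbb{E}\big(\sum_{p\le y}Y_pw_pp^{-1/2}\big)^{2j}$. Here the $Y_p$ are independent, and $Y_p$ has the distribution of $a_c(p)$ for $c$ uniform modulo $p$. By orthogonality $\sum_{c\bmod p}b_c(p)=0$, so $\mathbb{E}Y_p=-b_0(p)/p^3\ll p^{-2}$. The random sum thus has bounded mean. By Hoeffding's inequality it is sub-Gaussian with variance parameter $O(\log\log C)$. Its $2j$-th moment is therefore at most $(O(j\log\log C))^j$.
\end{proof}

We need only an unspecified power of the logarithm in the moment bound. For this a single Dirichlet polynomial at each level of deviation suffices. This short version of the argument of \cite{Sou09} also appears in \cite[Section 5.5]{Zen21}.

\begin{lem}\label{moment}
For $C\ge1$ and real $t$,
$$\sum_{\substack{c\in\cG\\ \|c\|\le C}}|L(\tfrac12+it,c)|^4\ll C^3(\log2C)^{O(1)}(1+|t|)^{O(1)}.$$
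\end{lem}

\begin{proof}
If $|t|>C$ or $C$ is bounded, this follows from the convexity bound. Otherwise put
$$\mathcal{V}(c)=\log|L(\tfrac12+it,c)|-A_0\sum_{p\mid F^\vee(c)}p^{-1/2}.$$
We claim that, for a large constant $A_2$ and all $V\ge A_2\log\log C$,
\begin{equation}\label{tail}
\#\{c\in\cG:\|c\|\le C,\ \mathcal{V}(c)>V\}\le C^3e^{-9V}.
\end{equation}
Let $y=C^{2A_0/V}$. If $y<10$, then Lemma \ref{sound}, applied with $10$ in place of $y$, gives $\mathcal{V}(c)\le 3V/4+O(1)$, and the set is empty. If $y\ge10$, the same lemma shows that the sum over $p\le y$ exceeds $V/4$ for every $c$ in the set. Lemma \ref{random} applies with $j=\lfloor V/(6A_0)\rfloor$, and bounds the number of such $c$ by
$$C^3\Big(\frac{16A_1j\log\log C}{V^2}\Big)^j\le C^3\Big(\frac{3A_1}{A_2}\Big)^j.$$
Since $j\ge V/(12A_0)$, this proves \eqref{tail} when $A_2$ is large enough.

It follows that $\sum_ce^{8\mathcal{V}(c)}\ll C^3(\log C)^{8A_2}$. Moreover $|L(\frac12+it,c)|^4\ll e^{4\mathcal{V}(c)}\tau(F^\vee(c))$. The lemma follows from the Cauchy--Schwarz inequality and the divisor bound \eqref{taubound} below.
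\end{proof}

\subsection{Setup}\label{setup}
We shall use three unconditional estimates, whose proofs are postponed to Section \ref{technical}. The first concerns the density $\rho$. Define
$$\kappa(k)=\prod_p\Big(1-\frac1p\Big)\sum_{j\ge v_p(k)}\rho(p^j),$$
so that $\kappa(1)=\mathfrak{S}_2$.

\begin{lem}\label{density}
The function $\rho$ is multiplicative, and $p^j\rho(p^j)=1+O(p^{-1/2})$ uniformly in $p$ and $j\ge1$. We have $\kappa(k)\ll\tau(k)^{O(1)}/k$, and for $Z\geq1$,
\begin{equation}\label{meanone}
\sum_{d\le Z}\rho(kd)=\kappa(k)\log Z+O\big(\tau(k)^{O(1)}/k\big).
\end{equation}
For $2\le Z_1,Z_2\le Z$,
\begin{equation}\label{meantwo}
\sum_{\substack{d_1\le Z_1,\ d_2\le Z_2\\ d_1d_2\le Z}}\rho(d_1d_2)=\mathfrak{S}_3\vol\{0\le y_i\le\log Z_i,\ y_1+y_2\le\log Z\}+O(\log Z).
\end{equation}
\end{lem}

\begin{lem}\label{upper}
For $G\in\{F,F^\vee\}$ and $Z\ge1$,
\begin{equation}\label{taubound}
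\sum_{\|x\|\le Z,\ G(x)\ne0}\tau(G(x))^4\ll Z^3(\log 2Z)^{O(1)}.
\end{equation}
Moreover
\begin{equation}\label{deltabound}
\sums_{\|x\|\le2P}\Delta(n)\ll P^3(\log\cL)^{11/4},\qquad\sums_{\|x\|\le2P}\Delta_3(n)\ll P^3\cL^{3/4}.
\end{equation}
\end{lem}

\begin{lem}\label{squares}
Let $1\le S\le S'\le P$. The number of primitive $x$ with $\|x\|\le2P$ such that $s^2\mid F(x)$ for some $s\in[S,S']$ is $\ll P^3\cL^{O(1)}(1/S+S'/P)$.
\end{lem}

By \eqref{taubound} and Cauchy--Schwarz, any set $\mathcal{X}$ of $O(\varepsilon P^3)$ vectors of norm at most $2P$ satisfies
\begin{equation}\label{negligible}
\sums_{x\in\mathcal{X}}\tau(n)^2\ll\varepsilon^{1/2}P^3\cL^{O(1)}.
\end{equation}

We now begin the proof of Lemma \ref{level}. Let $R=\cL^{A''}$. We take $A''$ large in terms of $A$, and then $A'$ large in terms of $A''$.

First we remove the moduli with a large square factor, so that we never need to estimate $S_c$ at prime powers. Given $d$, let $r$ be the product of the primes $p\nmid k$ which divide $q$ exactly once. Put $r_i=(r,d_i)$, $d_i=f_ir_i$ and $q_0=q/r=kf_1\cdots f_m$. For each tuple $f$ that arises, $(r_1,\dots,r_m)$ runs over all tuples whose product is squarefree and coprime to $q_0$.

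If $q_0>R$, then $q$ has a squarefull divisor exceeding $R/k$. Hence $s^2\mid q$ for some $s\ge(R/k)^{1/3}$. Also $s^2\le4kD\le(P/R)^2$. For each $x$ there are at most $\tau(n)^2$ tuples $d$ with $q\mid F(x)$. By Lemma \ref{squares} and \eqref{negligible}, the terms with $q_0>R$ contribute $O(P^3\cL^{O(1)}(R/k)^{-1/6})$ to the left-hand side of \eqref{leveleq}. Since $\rho(q)\ll\tau(q)/q$, the same bound holds for their contribution to the right-hand side. This is acceptable.

Next we remove the condition that $x$ is primitive, using
$$1_{x\text{ primitive}}=1_{(x,q)=1}\sum_{\ell\mid x,\ (\ell,q)=1}\mu(\ell).$$
On replacing $x$ by $\ell x$, the conditions $(x,q)=1$ and $q\mid F(x)$ are unchanged. By \eqref{taubound} the terms with $\ell>R$ contribute $O(P^3\cL^{O(1)}R^{-2})$. For $\ell\le R$ we apply Poisson summation,
$$\sum_{\substack{(x,q)=1\\ q\mid F(x)}}\Psi\Big(\frac{\ell x}P,z_d\Big)=\Big(\frac P{\ell q}\Big)^3\sum_{c\in\Z^3}S_c(q)\,\widehat\Psi\Big(\frac{Pc}{\ell q},z_d\Big),$$
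where the Fourier transform is taken in the first variable. We have
$$\frac{S_0(q)}{q^3}\sum_{(\ell,q)=1}\frac{\mu(\ell)}{\ell^3}=\frac{\rho(q)}{\zeta(3)}.$$
So $c=0$ gives the main term of \eqref{leveleq}, with another error $O(P^3\cL^{O(1)}R^{-2})$ from completing the sum over $\ell$.

It remains to bound the terms with $c\ne0$. Fix one of the at most $R^3$ choices of $\ell$ and $f$, and put
$$N_i=\frac{D_i}{f_i},\qquad N=N_1\cdots N_m\le D,\qquad C_0=\frac{\ell q_0N}P\le\frac{R^2N}P.$$
We may assume that $N_i\ge\frac12$, as otherwise the sum is empty. Since $|S_c(q_0)|\le q_0^3$, this choice contributes at most
\begin{equation}\label{reduction}
\frac{P^3}{N^2}\sum_{c\ne0}|T_c|,\qquad T_c=\sum_{\substack{r_1\cdots r_m\text{ squarefree}\\ (r_1\cdots r_m,\ell q_0)=1}}b_c(r_1\cdots r_m)\,\Phi_c\Big(\frac{r_1}{N_1},\dots,\frac{r_m}{N_m}\Big).
\end{equation}
Here, with $\pi_z=z_1\cdots z_m$,
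$$\Phi_c(z)=\pi_z^{-2}\,\widehat\Psi\Big(\frac c{C_0\pi_z},z\Big)=\pi_z\int_{\R^3}\Psi(\pi_z\xi,z)\,e\Big(-\frac{c\cdot\xi}{C_0}\Big)d\xi.$$
We estimate the last integral either trivially or after four integrations by parts. This shows that the derivatives of $\Phi_c$ of order at most $j$ are
\begin{equation}\label{Phi}
\ll_j\cL^{A(j+4)}W(c),\qquad W(c)=\min\big(1,(C_0/\|c\|)^4\big).
\end{equation}

Every nonzero frequency is uniquely of the form $gc$ with $g\in\N$ and $c\in\cG\cup\cE$. We sum over $c$ by dividing into dyadic ranges. If $\theta\in\{2,3\}$ and $a(c)\geq0$, this gives
\begin{equation}\label{dyadic}
\sum_{0<\|c\|\le C}a(c)\ll C^\theta(\log2C)^{O(1)}\ \ (C\geq1)\quad\Longrightarrow\quad\sum_{c\neq0}a(c)W(gc)\ll\Big(\frac{C_0}g\Big)^\theta\cL^{O(1)}.
\end{equation}

\subsection{Generic Lines - the Set $\cG$}
For these lines the Dirichlet series behind $T_{gc}$ agrees with a product of copies of $L(s,c)$, up to a factor that is small on average. We cut this factor off at $P^2$, which lets us move all the way to the critical line.

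\begin{lem}\label{generic}
We have
$$\sum_{g\ge1}\sum_{c\in\cG}|T_{gc}|\ll R\cL^{O(A)}N^{1/2}C_0^3.$$
\end{lem}

\begin{proof}
For $s=(s_1,\dots,s_m)$ define the Dirichlet polynomial
$$H(s)=\prod_{p\le P^2}\bigg\{\Big(1+1_{p\nmid\ell q_0}\,b_{gc}(p)\sum_{i=1}^mp^{-s_i}\Big)\prod_{i=1}^mL_p(s_i,c)^{-1}\bigg\}.$$
The variables in $T_{gc}$ satisfy $r_i\le2D\le P^2$. In this range the coefficients of $H(s)\prod_iL(s_i,c)$ are exactly those occurring in $T_{gc}$. Let $\widetilde\Phi_{gc}$ be the Mellin transform of $\Phi_{gc}$. We apply Mellin inversion and shift the contours, which is possible since $L(s,c)$ is entire and of polynomial growth in vertical strips. We get
$$T_{gc}=\frac1{(2\pi i)^m}\int_{(1/2)}\cdots\int_{(1/2)}\widetilde\Phi_{gc}(s)H(s)\prod_{i=1}^mN_i^{s_i}L(s_i,c)\,ds.$$

We estimate the factors of $H$ on these lines with \eqref{btrivial} and \eqref{blambda}. If $p\nmid g\ell q_0F^\vee(c)$, the terms $\lambda_c(p)p^{-s_i}$ cancel and the factor is $1+O(1/p)$. If $p\mid g$ it is $O(\sqrt p)$. In the remaining cases it is $1+O(p^{-1/2})$. Therefore
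$$H(s)\ll\cL^{O(1)}g\,\tau(\ell q_0)\,\tau(F^\vee(c))\ll R\cL^{O(1)}g\,\tau(F^\vee(c)).$$
By H\"older's inequality, Lemma \ref{moment} and \eqref{taubound},
$$\sum_{\substack{c\in\cG\\ \|c\|\le C}}\tau(F^\vee(c))\prod_{i=1}^m|L(s_i,c)|\ll C^3(\log2C)^{O(1)}(1+\|s\|)^{O(1)}.$$
By \eqref{Phi} we have $\widetilde\Phi_{gc}(s)\ll_j\cL^{A(j+4)}W(gc)(1+\|s\|)^{-j}$. We fix $j$, in terms of $F$, so large that the integral over $s$ converges. Then \eqref{dyadic} bounds the sum in the lemma by
$$\ll R\cL^{O(A)}N^{1/2}\sum_{g\ge1}g\Big(\frac{C_0}g\Big)^3,$$
as required.
\end{proof}

\subsection{Exceptional Lines - the Set $\cE$}\label{exceptionalsec}
Here we use no cancellation at all, and rely instead on the scarcity of these lines. The exponent $2$ in the next lemma is exactly what we need. It cannot be lowered if $\cC$ has a rational point.

\begin{lem}\label{reducible}
The number of $c\in\cE$ with $\|c\|\le C$ is $\ll C^2(\log2C)^{O(1)}$.
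\end{lem}

\begin{proof}
If $c\in\cE$, then $F_c$ has an irreducible factor of degree $j$, where $j=1$, or else $j=2$ and $\delta=4$. The line therefore passes through a closed point $Z$ of $\cC$ of degree $j$. In a reduced basis $F_c$ has coefficients $\ll C^{O(1)}$, so the geometric points of $Z$ have logarithmic height $O(\log2C)$. A given $Z$ lies on $O(C^2)$ of our lines. It thus suffices to show that there are $\ll(\log 2C)^{O(1)}$ possibilities for $Z$.

Let $J$ be the Jacobian of $\cC$ and $\mathfrak{h}$ the class of a line section. Under the morphism $Q\mapsto\delta[Q]-\mathfrak{h}$ from $\cC$ to $J$, the N\'eron--Tate height of the image is $O(1+h(Q))$. Hence $\delta[Z]-j\mathfrak{h}\in J(\Q)$ has N\'eron--Tate height $O(\log2C)$. By the Mordell--Weil theorem there are $\ll(\log2C)^{\operatorname{rank}J(\Q)/2}$ such elements. Each determines the class $[Z]$ up to $\delta$-torsion. Finally, $[Z]$ determines $Z$. For $j=1$ this holds because $\cC$ has positive genus, and for $j=2$ because a smooth plane quartic is not hyperelliptic.
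\end{proof}

\begin{lem}\label{exceptional}
We have
$$\sum_{g\ge1}\sum_{c\in\cE}|T_{gc}|\ll\cL^{O(A)}NC_0^2.$$
\end{lem}

\begin{proof}
By \eqref{btrivial} and \eqref{Phi},
$$T_{gc}\ll\cL^{4A}W(gc)\sum_{r\le4N}\tau(r)^{O(1)}(r,g)\ll\cL^{O(A)}N\tau(g)^{O(1)}W(gc).$$
Now use Lemma \ref{reducible}, then \eqref{dyadic} with $\theta=2$, and finally the convergence of $\sum_g\tau(g)^{O(1)}g^{-2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{level}]
Insert Lemmas \ref{generic} and \ref{exceptional} into \eqref{reduction}, and recall that $C_0\le R^2N/P$ and $N\le D$. After summing over $\ell$ and $f$, the nonzero frequencies contribute
$$\ll R^{10}\cL^{O(A)}\big(D^{3/2}+PD\big)\ll P^3\cL^{10A''+O(A)-A'}.$$
This is $O(P^3\cL^{-A})$ when $A'$ is large enough. All other terms were dealt with in Section \ref{setup}.
\end{proof}

\subsection{Auxiliary Lemmas}\label{technical}
We now prove the three estimates stated in Section \ref{setup}.

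\begin{proof}[Proof of Lemma \ref{density}]
Multiplicativity follows from the Chinese Remainder Theorem. At a prime of good reduction, Hensel's lemma and the Weil bound give
$$p^j\rho(p^j)=\frac{p\,\#\cC(\FF_p)}{p^2+p+1}=1+O(p^{-1/2}).$$
At each of the finitely many other primes there is a power of $p$ modulo which $F$ and $\nabla F$ have no common primitive zero. Hensel's lemma then gives $p^j\rho(p^j)\ll1$.

Write $kd\rho(kd)=\sum_{a\mid d}h_k(a)$. The series $\sum_a|h_k(a)|a^{-3/4}$ is an Euler product whose factors are $1+O(p^{-5/4})$ for $p\nmid k$ and $O(1)$ for $p\mid k$. It is therefore $\ll\tau(k)^{O(1)}$. Also $\sum_ah_k(a)/a=k\kappa(k)$. Since $\sum_{b\le Z/a}1/b=\log Z+O(\log2a)$ for every $a\ge1$, we obtain \eqref{meanone} and the bound for $\kappa(k)$.

In the same way $d_1d_2\rho(d_1d_2)=\sum_{a_1\mid d_1,\,a_2\mid d_2}h(a_1,a_2)$, where
$$\sum_{a_1,a_2}\frac{|h(a_1,a_2)|}{(a_1a_2)^{3/4}}<\infty,\qquad\sum_{a_1,a_2}\frac{h(a_1,a_2)}{a_1a_2}=\mathfrak{S}_3.$$
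Put $d_i=a_ib_i$. By comparison with an integral, the sum of $1/(b_1b_2)$ over the resulting range equals the volume in \eqref{meantwo} up to $O(\log Z\cdot\log2a_1a_2)$. This proves \eqref{meantwo}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{upper}]
We use Theorem 1.9 of Chan, Koymans, Pagano and Sofos \cite{CKPS24}, a bound of Nair--Tenenbaum type \cite{NT98}. Let $G$ be a nonzero integral ternary form, and let $h(q)$ be the proportion of $x\in(\Z/q\Z)^3$ with $q\mid G(x)$. We have the standard bounds $h(p^j)\ll1/p$ and $h(p^j)\ll j^2p^{-j/\deg G}$. For $q\le Z$, the number of $\|x\|\le Z$ with $q\mid G(x)\ne0$ is $8Z^3h(q)+O(qZ^2)$. These facts verify the hypotheses of that theorem. Its conclusion is that, if $f\ge0$ satisfies $f(ab)\le\tau(b)^4f(a)$ for all $a,b$, then
\begin{equation}\label{ckps}
\sum_{\|x\|\le Z,\ G(x)\ne0}f(|G(x)|)\ll Z^3\prod_{p_0<p\le8Z^3}(1-h(p))\sum_{a\le8Z^3}f(a)h(a),
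\end{equation}
where $p_0$ depends on $G$. For $f=\tau^4$ the last sum is at most $\prod_{p\le8Z^3}(1+O(1/p))$, and \eqref{taubound} follows.

Now let $G=F$. Sorting $x$ by the power of $p$ that divides it, we deduce from Lemma \ref{density} that $h(p)=1/p+O(p^{-3/2})$ and $h(p^j)\ll jp^{-3j/4}$. Hence the product in \eqref{ckps} is $\ll1/\log Z$, and the sum of $\tau(b)^4h(b)$ over squarefull $b$ converges. We may therefore restrict the last sum in \eqref{ckps} to squarefree $a$, at the cost of a constant factor. For such $a$ we have $ah(a)\le\sum_{b\mid a}\tau(b)^{O(1)}b^{-1/2}$. Using $f(ab)\le\tau(b)^4f(a)$ once more, we see that \eqref{ckps} is
$$\ll\frac{Z^3}{\log Z}\sum_{a\le8Z^3}\frac{f(a)}a.$$
Both $\Delta$ and $\Delta_3$ are permissible choices of $f$, since $\Delta(ab)\le\tau(b)\Delta(a)$ and $\Delta_3(ab)\le\tau_3(b)\Delta_3(a)$. Now \eqref{deltabound} follows by partial summation from
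$$\sum_{a\le Z}\Delta(a)\ll Z(\log\log Z)^{11/4},\qquad\sum_{a\le Z}\Delta_3(a)\ll Z(\log Z)^{3/4}.$$
The first bound is due to Koukoulopoulos and Tao \cite{KT23}. The second is a weak form of a bound of Hooley \cite{Hoo79}, whose exponent is $\sqrt3-1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{squares}]
A primitive $x$ with $q\mid F(x)$ reduces to a point of $\cC(\Z/q\Z)$. By Lemma \ref{density} there are $\ll q\tau(q)^{O(1)}$ such points. The integer vectors congruent to a multiple of a given point form a lattice of determinant $q^2$ containing $q\Z^3$. Its successive minima satisfy $\lambda_3\le q$, and so $\lambda_1\lambda_2\gg q$. If $\lambda_2>2P$, the lattice contains at most two primitive vectors of norm at most $2P$. Otherwise it contains $O(P^2/q+P^3/q^2)$ vectors of that size. Taking $q=s^2$, the number we want is
$$\ll\sum_{S\le s\le S'}\tau(s)^{O(1)}\Big(\frac{P^3}{s^2}+P^2+s^2\Big)\ll P^3\cL^{O(1)}\Big(\frac1S+\frac{S'}P\Big).\qedhere$$
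\end{proof}

\subsection{Proof of Theorem \ref{divisor}}\label{divisorsec}
We first combine Lemma \ref{level} with the bound for $\Delta$, in a form that also serves for Theorem \ref{manin}.

\begin{lem}\label{range}
Let $w$ be an $A$-admissible function, supported in $[-2,2]^3$, which vanishes when $F(\xi)=0$. For $k\le\cL^A$ and $1\le Z\le P^2$,
$$\sums_xw\Big(\frac xP\Big)\#\{Z\le d\le P^2: kd\mid n\}=\frac{\kappa(k)P^3}{\zeta(3)}\log\Big(\frac{P^2}Z\Big)\int w+O\big(\tau(k)^{O(1)}P^3(\log\cL)^{15/4}\big).$$
\end{lem}

\begin{proof}
Fix a smooth $\psi\geq0$, supported in $[\frac12,2]$, with $\sum_{j\ge0}\psi(d/2^j)=1$ for $d\geq1$. Apply Lemma \ref{level} with $\Psi(\xi,z)=w(\xi)\psi(z)$ to each $D=2^j$ in the range $2Z\le D\le P^2\cL^{-A'}$. The errors add up to $O(P^3)$. The $d\in[Z,P^2]$ which are not fully counted lie in $O(\log\cL)$ intervals of the form $(Z',eZ']$. For each $x$ they account for $O(\Delta(n)\log\cL)$ divisors $kd$ of $n$, which is acceptable by \eqref{deltabound}. The main terms are summed with \eqref{meanone}.
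\end{proof}

From now on $A$ is a large constant depending only on $F$, and $\eta=\cL^{-A}$. We smooth the region of summation as follows. After a unimodular change of variables the coefficient of $x_1^\delta$ in $F$ is nonzero. Fixing the other two variables, we see that the set where $\|\xi\|\le1$ and $|F(\xi)|\le2\eta$ has volume $O(\eta^{1/4})$ and contains $O(\eta^{1/4}P^3)$ points $x/P$. Let $\mathcal{B}$ be either the cube $\|\xi\|\le1$ or the shell $\frac12<\|\xi\|\le1$. We can then choose an $A$-admissible function $w_0\colon\R^3\to[0,1]$, supported in
$$\{\xi\in\mathcal{B}:|F(\xi)|\ge\eta\},$$
which differs from $1_{\mathcal{B}}$ only on a set satisfying the same two bounds. By \eqref{negligible},
\begin{equation}\label{smooth}
\sums_x\Big(1_{\mathcal{B}}\Big(\frac xP\Big)-w_0\Big(\frac xP\Big)\Big)\tau(n)^2\ll P^3\cL^{-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{divisor}]
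Take $\mathcal{B}$ to be the cube, so that $\int w_0=8+O(\eta^{1/4})$. By \eqref{smooth} we may insert the weight $w_0(x/P)$ in both sums. On its support $\eta P^\delta\le n\ll P^\delta$.

Let $\delta=4$. Pairing each divisor with its complement gives
$$\tau(n)=2\,\#\{d\le P^2:d\mid n\}+O(\Delta(n)\log\cL).$$
Now \eqref{tau2} follows from \eqref{deltabound} and Lemma \ref{range} with $k=Z=1$.

Let $\delta=3$. Fix a smooth function $V\colon(0,\infty)\to[0,1]$ equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$. Put $Y=P\cL^{A'+1}$ and $V_i=V(d_i/Y)$. We sum the identity
$$1=(1-V_3)+V_3(1-V_2)+V_3V_2(1-V_1)+V_1V_2V_3$$
over $d_1d_2d_3=n$. The last term forces $n/(4Y^2)\le d_i\le2Y$ for each $i$. Relabelling the variables in the other terms, we find that
\begin{equation}\label{hyperbola}
\tau_3(n)=\sum_{d_1d_2\mid n}\Big(1-V\Big(\frac n{Yd_1d_2}\Big)\Big)(1+V_1+V_1V_2)+O\big(\Delta_3(n)(\log\cL)^2\big).
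\end{equation}
By \eqref{deltabound} the error contributes $O(P^3\cL)$.

In the sum we have $d_1d_2\le n/Y\ll P^2\cL^{-A'-1}$. We insert the partition of unity $\psi$ in both $d_1$ and $d_2$. The resulting $O(\cL^2)$ weights are $A$-admissible, because $y\mapsto V(e^y)$ has bounded derivatives and the derivatives of order $j\geq1$ of $\log|F(\xi)|$ are $O_j(\eta^{-j})$ on the support of $w_0$. By Lemma \ref{level} with $m=2$, the sum in \eqref{hyperbola} contributes
$$\frac{P^3}{\zeta(3)}\int w_0(\xi)\sum_{d_1,d_2}\rho(d_1d_2)\Big(1-V\Big(\frac{P^3|F(\xi)|}{Yd_1d_2}\Big)\Big)(1+V_1+V_1V_2)\,d\xi+O(P^3).$$
Each of the three inner sums lies between two sums of the type \eqref{meantwo}. In these $\log Z=2\cL+O(\log\cL)$, and each $Z_i$ either equals $Z$ or satisfies $\log Z_i=\cL+O(\log\cL)$. The three volumes are $2\cL^2$, $\frac32\cL^2$ and $\cL^2$, up to $O(\cL\log\cL)$. They add up to $\frac92\cL^2$, and \eqref{tau3} follows.
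\end{proof}

\subsection{Proof of Theorem \ref{manin}}
\begin{proof}[Proof of Theorem \ref{manin}]
We start by parametrizing the fibres. Let $(u,v,t)$ be primitive with $uv=F(x)t^2\ne0$ and $t>0$. Every prime factor of $t$ divides exactly one of $u$ and $v$. Hence there are unique positive integers $a,b,d,d'$ with
$$|u|=da^2,\quad|v|=d'b^2,\quad t=ab,\quad dd'=n,\quad(a,b)=(a,d')=(b,d)=1.$$
Conversely, such integers give two primitive solutions, according to the sign of $u$. Each point of $\PP^2(\Q)$ comes from two primitive vectors $x$. Therefore
$$N(B)=\sums_x\ \sum_{dd'=n}M(x,d),$$
where $M(x,d)$ counts the pairs $(a,b)\in\N^2$ which satisfy the coprimality conditions and lie in
$$\cR=\big\{0<a\le\sqrt{Y/d},\ \ 0<b\le\sqrt{Y/d'},\ \ ab\le Y/\|x\|^2\big\},\qquad Y=\frac B{\|x\|}.$$
The area of $\cR$ does not depend on $d$. It equals $B\Theta(x)$, where
$$\Theta(\xi)=\frac1{\|\xi\|^3}\,\vartheta\Big(\frac{\sqrt{|F(\xi)|}}{\|\xi\|^2}\Big),\qquad\vartheta(s)=\begin{cases}1+\log(1/s)&\text{if }s\le1,\\ 1/s&\text{if }s\ge1.\end{cases}$$
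The region $\cR$ is stable under decreasing either coordinate, so $M(x,d)\le B\Theta(x)$.

For $P=2^j$ let $N_P$ be the contribution of $P/2<\|x\|\le P$. It vanishes for $P>2B^{1/3}$, and it is $O(B)$ for bounded $P$. Let $P$ be large, and take $w_0$ as in Section \ref{divisorsec} with $\mathcal{B}$ the shell. Since $\Theta(x)\ll P^{-3}\cL$, \eqref{smooth} shows that inserting $w_0(x/P)$ changes $N_P$ by $O(B)$.

We next evaluate $M(x,d)$ for $x/P$ in the support of $w_0$. It vanishes unless $d,d'\le Y$. By M\"obius inversion,
$$M(x,d)=\sum_{k_0\geq1}\sum_{k_1\mid d}\sum_{k_2\mid d'}\mu(k_0)\mu(k_1)\mu(k_2)\,\#\{(a,b)\in\cR\cap\N^2:\ell_1\mid a,\ \ell_2\mid b\},$$
where $\ell_1=[k_0,k_2]$ and $\ell_2=[k_0,k_1]$. Write $U=\sqrt{Y/d}$ and $U'=\sqrt{Y/d'}$, and note that $\vol\cR\ge\sqrt\eta\,UU'$. The last count is at most $\vol\cR/(\ell_1\ell_2)$, and it falls short of this by at most $U+U'$. With $\theta=1/\log\cL$, the difference is thus at most
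$$\frac{\vol\cR}{\ell_1\ell_2}\min\Big(1,\frac{2\ell_1\ell_2}{\sqrt\eta\min(U,U')}\Big)\ll\frac{\vol\cR}{(\ell_1\ell_2)^{1-\theta}}\Big(\frac{\max(d,d')}Y\Big)^{\theta/2}.$$
The sum of $(\ell_1\ell_2)^{\theta-1}$ over squarefree $k_0,k_1,k_2$ is
$$\ll\prod_{p\mid n}\big(1+O(p^{\theta-1})\big)\ll(\log\cL)^{O(1)},$$
as one sees by separating the primes $p\le\cL$ from the $O(\cL)$ larger ones. Moreover
$$\sum_{d\mid n,\ d\le Y}(d/Y)^{\theta/2}\ll\Delta(n)\log\cL,$$
and $\Theta(x)\ll P^{-3}\log\cL$ on the support of the weight. By \eqref{deltabound} these errors contribute $O(B(\log\cL)^{O(1)})$ to $N_P$.

The main term of $M(x,d)$ is $B\Theta(x)\varphi(d,d')$. Here $\varphi(d,d')$ is an Euler product whose factor at $p$ is $1-p^{-2}$, $1-p^{-1}$ or $(1-p^{-1})^2$, according as $p$ divides none, one or both of $d$ and $d'$. With $\sigma$ the sum of divisors function, this says that
\begin{equation}\label{phi}
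\varphi(d,d')=\frac1{\zeta(2)}\sum_{k_1\mid d,\ k_2\mid d'}\frac{\mu(k_1k_2)}{\sigma(k_1k_2)}.
\end{equation}
Put $Z=\min(P^2,\max(1,P^5/B))$. Both $\sqrt n/P^2$ and $(n/Y)/(P^5/B)$ lie between two fixed powers of $\cL$. The symmetry between $d$ and $d'$ therefore gives
$$\sum_{\substack{dd'=n\\ d,d'\le Y}}\varphi(d,d')=2\sum_{\substack{d\mid n\\ Z\le d\le P^2}}\varphi(d,n/d)+O(\Delta(n)\log\cL).$$
The function $w_0\Theta$ is $O(\log\cL)$ and has Lipschitz constant $O(\eta^{-2})$. Convolving it with a bump function at scale $\eta^3$ gives a function $w=w_0\Theta+O(\eta)$ such that $w/\log\cL$ satisfies the hypotheses of Lemma \ref{range}, with $3A$ in place of $A$. As $\Theta$ is homogeneous of degree $-3$, Lemma \ref{upper} shows that
$$N_P=\frac{2B}{P^3}\sums_xw\Big(\frac xP\Big)\sum_{\substack{d\mid n\\ Z\le d\le P^2}}\varphi(d,n/d)+O\big(B(\log\cL)^{O(1)}\big).$$

Insert \eqref{phi} and write $k=k_1k_2$. The terms with $k>\cL^A$ contribute $O(\eta\,\tau(n)^3)$ to the inner sum, which is negligible by \eqref{taubound}. For $k\le\cL^A$ we put $d=k_1d''$, so that $kd''\mid n$ and $Z/k_1\le d''\le P^2/k_1$. Replacing this range by $[Z,P^2]$ changes the count by $O(\Delta(n)\log\cL)$. We then apply Lemma \ref{range}. The errors are acceptable because $\sum_{k\le\cL^A}\tau(k)^{O(1)}/k\ll(\log\cL)^{O(1)}$. Completing the sum over $k$ with the bound for $\kappa(k)$ in Lemma \ref{density}, we arrive at
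\begin{equation}\label{block}
N_P=2\,\mathfrak{S}\,\mathfrak{I}\,B\log(P^2/Z)+O\big(B(\log\cL)^{O(1)}\big),
\end{equation}
where
$$\mathfrak{S}=\frac1{\zeta(2)\zeta(3)}\sum_{k\geq1}\frac{\mu(k)\tau(k)\kappa(k)}{\sigma(k)},\qquad\mathfrak{I}=\int_{1/2<\|\xi\|\le1}\Theta(\xi)\,d\xi.$$
Here we also used $\int w=\mathfrak{I}+O(\eta^{1/5})$, which holds since $\Theta$ has only a logarithmic singularity along $F=0$.

The Euler factor of $\mathfrak{S}$ at $p$ is
$$\Big(1-\frac1{p^2}\Big)\Big(1-\frac1{p^3}\Big)\Big(1-\frac1p\Big)\Big(1+\frac{p-1}{p+1}\sum_{j\ge1}\rho(p^j)\Big)=\Big(1-\frac1p\Big)^3\omega_p.$$
The integral over $u$ in the definition of $\omega_\infty$ equals $4\Theta(x)$. By homogeneity,
$$\mathfrak{I}=2\log2\int_{\R^2}\Theta(x_1,x_2,1)\,dx_1\,dx_2=\frac{\log2}2\,\omega_\infty.$$
Finally $\log(P^2/Z)=\max(0,\min(2\log P,\log B-3\log P))$. The sum of this over $P=2^j$ is $(\log B)^2/(15\log2)+O(\log B)$. Summing \eqref{block} gives the asserted asymptotic formula.

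It remains to compare $c$ with the prediction of \cite{Pey95}. Let $H$ be the pullback to $X$ of a line in $\PP^2$, and consider the divisors
$$S_1=\{u=t=0\},\quad S_2=\{v=t=0\},\quad E_1=\{u=F=0\},\quad E_2=\{v=F=0\}.$$
The classes $H,S_1,S_2$ form a basis of the geometric Picard group, and
$$E_1\sim2H-S_1+S_2,\qquad E_2\sim2H+S_1-S_2,\qquad-K_X\sim3H+S_1+S_2.$$
The Galois action on this group is trivial. So the cohomological constant is $1$, there is no Brauer--Manin obstruction, and the convergence factors are $(1-1/p)^3$.

The multiplicative group acts on $X$ by $(u,v)\mapsto(\lambda u,\lambda^{-1}v)$, and every effective divisor is equivalent to an invariant one. The components of an invariant divisor are among $S_1,S_2,E_1,E_2$ or are pulled back from $\PP^2$. Since $4H\sim E_1+E_2$, these four divisors generate the effective cone. Peyre's cone constant is therefore
$$\frac1{2!}\int_{\substack{y_1,y_2\ge0\\ |y_1-y_2|\le2y_0}}e^{-3y_0-y_1-y_2}\,dy_0\,dy_1\,dy_2=\frac12\int_0^\infty e^{-3y_0}(1-e^{-2y_0})\,dy_0=\frac1{15}.$$

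In the chart $x_3=t=1$ the Tamagawa measure of $X(\R)$ is the integral $\omega_\infty$. At a prime $p$, the fibre above a primitive $x$ with $v_p(F(x))=\nu$ has measure
$$\int_{\Q_p}\frac{du}{|u|_p\max(|u|_p,|F(x)/u|_p,1)}=1+\frac1p+\Big(1-\frac1p\Big)\nu.$$
The base $\PP^2(\Q_p)$ has measure $1+p^{-1}+p^{-2}$, and the mean of $\nu$ on it is $\sum_{j\ge1}\rho(p^j)$. Thus $X(\Q_p)$ has measure $\omega_p$, and $c$ is Peyre's constant.
\end{proof}

\end{document}
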